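\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}

\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\pf}{\textit{Proof:} }
\newcommand{\fin}{\hfill$\square$\medskip}

\begin{document}

\begin{center}
\LARGE{On Abelian Varieties With A Theta Characteristic\\ And Their Moduli}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that the moduli space $\A_5^-$ of principally polarized abelian fivefolds with an odd theta characteristic is rational, whereas its even counterpart $\A_5^+$ is of general type. The rationality comes from a fibration of $\A_5^-$ in rational curves, which has a toroidal boundary divisor as a section. We then determine, in every dimension $g\geq 2$ and for every odd level, which moduli spaces of principally polarized abelian varieties with a symmetric theta structure and a theta characteristic are unirational.
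\end{abstract}

\section*{Introduction}

We work over $\C$. For $n$ odd, let $\A_g(n)^+$ and $\A_g(n)^-$ be the moduli spaces of principally polarized abelian varieties (ppav) of dimension $g$ with a symmetric theta structure of level $n$ and an even, respectively odd, theta characteristic. For $n=1$ we write $\A_g^{\pm}$. Bolognesi \cite{Bo} proved that $\A_2(3)^-$ is rational, by identifying its forgetful map to $\A_2(3)$ with Coble's parametrization of the Burkhardt quartic. Other polarizations on surfaces were then studied by Bolognesi and Massarenti \cite{BM}.

In higher dimension much is known about $\A_g$ itself. It is rational for $g\leq 3$ and unirational for $g=4,5$ \cite{Cl,D1}; its Kodaira dimension is non-negative for $g=6$ \cite{DSS}; and it is of general type for $g\geq 7$, by work of Tai, Freitag and Mumford (see \cite{HS}). For curves, the effect of adding a theta characteristic was analysed by Farkas and Verra \cite{F,FV1}. For abelian varieties the critical dimension is five. To our knowledge no moduli space of ppav of that dimension was known to be rational. Our main result concerns the cover $\A_5^-\to\A_5$, which has degree 496.

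\begin{mainthm}\label{thm:A}
The moduli space $\A_5^-$ is rational. It is birational to
$$(\pr(\Sigma)\times \mathfrak{so}_{10})/Spin_{10},$$
where $\Sigma$ is a half-spin representation.
\end{mainthm}

The idea is the following. A general point of $\A_5^-$ is, in 27 ways, the Prym variety of a genus 6 curve $C$ with two odd theta characteristics. The curve lies on the quintic del Pezzo surface, and the two characteristics are cut out by elliptic curves $E_1,E_2$ everywhere tangent to $C$. The pencil spanned by $C$ and $E_1+E_2$ maps to a rational curve in $\A_5^-$. We show that the 27 curves obtained in this way coincide. They therefore define a fibration, and the member $E_1+E_2$ provides a section. This section is a boundary divisor attached to the root lattice $\mathsf{D}_5$, whose function field can be computed.

Theorem \ref{thm:A} is the main case of the following classification.

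\begin{mainthm}\label{thm:B}
Let $g\geq 2$ and let $n\geq 1$ be odd. The space $\A_g(n)^{\pm}$ is unirational if and only if it is one of
$$\A_2^{\pm},\qquad \A_3^{\pm},\qquad \A_4^{\pm},\qquad \A_5^-,\qquad \A_2(3)^-.$$
The Kodaira dimension of $\A_6^-$ is at least $10$. All the remaining spaces, in particular $\A_5^+$ and $\A_6^+$, are of general type.
\end{mainthm}

The new cases are those with $n=1$ and $g=4,5,6$. For $n\geq 3$ and $(g,n)\neq(2,3)$ already $\A_g(n)$ is known to be of general type \cite{HS}. We do not decide whether $\A_4^{\pm}$ or $\A_5$ are rational, and we do not compute the exact Kodaira dimension of $\A_6^-$.

We rely on the structure of the Prym map in genus 6, due to Donagi and Smith \cite{DS,D2}. The comparison of the two conic bundle structures on a threefold of bidegree $(2,2)$ is an idea of Verra \cite{V1}, and the four-nodal threefolds that we use come from \cite{FV2,V2}. Pluricanonical forms are constructed by the method of Tai and Mumford \cite{T,M2}. For even characteristics the theta-null divisor plays the same role as in \cite{F}.

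\section{Theta characteristics and Prym varieties}

\subsection{Theta characteristics}

We identify a theta characteristic $\kappa$ of a ppav $A$ with a symmetric theta divisor $\Theta_\kappa$. Its parity is that of the multiplicity of $\Theta_\kappa$ at the origin. Once $\kappa$ is fixed, a symmetric theta structure of odd level $n$ amounts to a level $n$ structure (\cite{Bo}, Section 2.2). So $\A_g(n)^\pm$ is the quotient of the Siegel space by the stabilizer of a characteristic in the principal congruence group $\Gamma_g(n)$.

We regard a period matrix as a complex symmetric bilinear form $\tau$ on a lattice $\Lambda$ of rank $g$, so that $A_\tau=Hom(\Lambda,\C)/(\Lambda^*+\tau\Lambda)$. The symmetric theta divisors have equations
\begin{equation}\label{eq:theta}
\vartheta_{a,b}(z,\tau)=\sum_{x\in\Lambda+a}e^{2\pi i\,b(x)}\,e^{\pi i\,\tau(x,x)+2\pi i\,z(x)},\qquad a\in\tfrac12\Lambda/\Lambda,\quad b\in\tfrac12\Lambda^*/\Lambda^*,
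\end{equation}
and the parity is that of $4b(a)$. If $\beta$ is an integral symmetric bilinear form on $\Lambda$, then
\begin{equation}\label{eq:fix}
\tau\mapsto\tau+\beta\ \text{ fixes } (a,b)\quad\Longleftrightarrow\quad e^{\pi i\beta(x,x)}\ \text{ is constant on }\Lambda+a.
\end{equation}

\subsection{Curves with two odd theta characteristics}

Let $\mathcal{R}_6$ be the moduli space of pairs $(C,\eta)$, where $C$ has genus 6 and $\eta$ is a line bundle of order two, and let $\pi:\widetilde C\to C$ be the associated cover. We use three known facts.

\begin{enumerate}
\item[(P1)] The Prym map $\mathcal{R}_6\to\A_5$ is dominant of degree 27 \cite{DS}. Its monodromy group is $W(E_6)$, acting as on the lines of a cubic surface \cite{D2}.
\item[(P2)] The cotangent space of $Prym(C,\eta)$ is $H^0(\omega_C\otimes\eta)$, and the codifferential of the Prym map is the multiplication $Sym^2H^0(\omega_C\otimes\eta)\to H^0(\omega_C^2)$ \cite{B2}. By (P1) it is bijective at a general point.
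\item[(P3)] The theta divisor is $\Xi=\{h^0(L)>0\}$, inside the variety of line bundles $L$ on $\widetilde C$ with norm $\omega_C$ and even $h^0$. Suppose that $\theta_1$ and $\theta_2=\theta_1\otimes\eta$ are theta characteristics of $C$ with $H^0(\theta_i)=\C s_i$. Then $\pi^*\theta_1$ is a smooth point and a centre of symmetry of $\Xi$, and the tangent hyperplane there has equation $s_1s_2\in H^0(\omega_C\otimes\eta)$ (\cite{M1}, Section 6).
\end{enumerate}

For a given $\eta$ there are 496 pairs $\{\theta,\theta\otimes\eta\}$ with both members odd. If $C$ is general, (P3) puts them in bijection with the odd characteristics of $Prym(C,\eta)$. Let $\cS$ be the moduli space of genus 6 curves with an unordered pair of distinct odd theta characteristics. It is thus birational to $\mathcal{R}_6\times_{\A_5}\A_5^-$, and we have a map of degree 27
$$P:\cS\dashrightarrow\A_5^-.$$

\begin{lem}\label{lem:prim}
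The space $\cS$ is irreducible. A rational map defined on $\cS$ either factors through $P$ or is injective on the general fibre of $P$.
\end{lem}

\pf The Galois closures of $\mathcal{R}_6$ and $\A_5^-$ over $\A_5$ have groups $W(E_6)$ and $Sp(10,\mathbb{F}_2)$. The second group is simple and larger than the first, so the two extensions are linearly disjoint. Hence $\cS$ is irreducible and $P$ has monodromy $W(E_6)$, which acts primitively on the 27 lines.\fin

\subsection{Threefolds of bidegree $(2,2)$}

Let $\V_k=H^0(\pr^2\times\pr^2,\cO(k,k))$. We write $F\in\V_2$ as $y^tM(x)y$, with $M$ a symmetric matrix of quadrics, and $v\in\V_1$ as $b(x)^ty$. The first projection of $\{F=0\}$ has discriminant $\Gamma=\{\det M=0\}$. Suppose that $\Gamma$ is a nodal curve, possibly smooth, and define $\cF$ by
$$0\to\cO_{\pr^2}(-4)^3\stackrel{M}{\longrightarrow}\cO_{\pr^2}(-2)^3\to\cF\to0.$$
The adjugate matrix of $M$ gives a perfect pairing $\cF\otimes\cF\to\cO_\Gamma$. The connected nodal curve $\widetilde\Gamma=Spec(\cO_\Gamma\oplus\cF)$ parametrizes the lines in the singular conics; let $\iota$ be its involution. Then
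\begin{equation}\label{eq:cot}
H^0(\omega_{\widetilde\Gamma})^-=H^0(\cF(3))=\V_1,
\end{equation}
and the square of $v$ is the restriction to $\Gamma$ of the sextic $b^t\,adj(M)\,b$. A prime will denote the corresponding objects for the second projection.

Fix $u_1,\dots,u_4\in\pr^2$ in general position. Their blow-up is the quintic del Pezzo surface $S$; put $H=-K_S$. A general genus 6 curve is isomorphic to a member of $|2H|$, unique up to the finite group $Aut(S)$ \cite{SB}. Let $V_1\subset\V_1$ be the space of forms vanishing at the four points $(u_j,u_j)$, and $V_2\subset\V_2$ the space of forms singular there.

For general $F\in V_2$ the sextic $\Gamma$ is irreducible with nodes exactly at the $u_j$, and $\widetilde\Gamma\to\Gamma$ is \'etale. Normalizing gives a pair $(C,\eta)$ with $C\in|2H|$, and the resulting map $V_2\dashrightarrow\mathcal{R}_6$ is dominant (\cite{FV2}, Theorem 1.4). By symmetry the same holds for $(C',\eta')$. The sections (\ref{eq:cot}) that vanish at the nodes are the regular forms on $\widetilde C$. Hence
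$$H^0(\omega_C\otimes\eta)=V_1=H^0(\omega_{C'}\otimes\eta').$$

\begin{prop}\label{pr:verra}
For general $F\in V_2$ the curves $C$ and $C'$ are not isomorphic. There is an isomorphism of ppav $Prym(C,\eta)\cong Prym(C',\eta')$, varying algebraically with $F$, whose codifferential is a homothety of $V_1$.
\end{prop}

\pf Let $\V_2^\circ\subset\V_2$ be the open set where both discriminants are nodal. Quadrics realize all 2-jets at a point $x\in\pr^2$. A singularity of $\Gamma$ at $x$ worse than a node imposes $1+2+1$, $3+1$ or $6$ conditions, according as $M(x)$ has corank 1, 2 or 3. So the complement of $\V_2^\circ$ has codimension at least two.

Over $\V_2^\circ$ the identity component $\mathcal{P}$ of $Ker(1+\iota)\subset Pic^0(\widetilde\Gamma)$ is a semi-abelian scheme, and so is $\mathcal{P}'$. Where $\Gamma$ and $\Gamma'$ are smooth, the cylinder maps identify both with the intermediate Jacobian of $\{F=0\}$ (\cite{B2}, Th\'eor\`eme 2.1; \cite{V1}). Homomorphisms of semi-abelian schemes extend from a dense open subset of a normal base (\cite{FC}, I.2.7). Thus $\mathcal{P}\cong\mathcal{P}'$ over all of $\V_2^\circ$.

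By (\ref{eq:cot}) the codifferential is a morphism $\phi:\V_2^\circ\to GL(\V_1)$. It extends to $\V_2$, and its determinant is a nowhere vanishing polynomial, hence a constant. Since $\phi(cF)$ is proportional to $\phi(F)$, we get $\phi(cF)=\phi(F)$ for all $c$, so $\phi$ is constant. By naturality it commutes with $SL_3\times SL_3$ up to a character, which must be trivial. By Schur's lemma $\phi$ is a homothety.

Now take $F$ general in $V_2$. The kernel of $\mathcal{P}_F\to Prym(C,\eta)$ is the kernel of the norm $(\C^*)^8\to(\C^*)^4$ between the toric parts of the Jacobians, which is connected. So $Prym(C,\eta)$ is the abelian part of $\mathcal{P}_F$, and we obtain the isomorphism. It respects polarizations because a very general ppav has Picard number one.

Finally suppose that $C\cong C'$ for general $F$. Then the cubic maps $d,d':V_2\to H^0(S,2H)$ given by the discriminants are proportional, up to a fixed automorphism of $S$. For general $x$ the matrix $M(x)$ is an arbitrary symmetric matrix, so $\det M(x)$ is an irreducible polynomial in $F$. As $C$ moves with $F$, the components of $d$ have no common factor. Therefore $d(F)=0$ implies $d'(F)=0$. Take $u_1,u_2,u_3$ to be the coordinate points, let $l_j$ be an equation of the line $\overline{u_ju_4}$, and put $F=\sum_{j=1}^3x_j^2\,l_j(y)^2\in V_2$. Then $d(F)=0$ and $d'(F)=(l_1l_2l_3)^2\neq0$, a contradiction.\fin

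\section{Pencils on the quintic del Pezzo surface}

\subsection{A rational curve through the general point of $\A_5^-$}

Let $E_1,E_2\in|H|$ be smooth curves, with equations $h_1,h_2$, meeting transversally at $p_1,\dots,p_5$. Put $C_0=E_1+E_2$. Let $\eta_0$ be a line bundle of order two on $C_0$ which is nontrivial on both components. Since $H|_{E_i}=p_1+\dots+p_5$ and $\eta_0|_{E_i}$ has no cohomology, evaluation at the nodes gives isomorphisms
\begin{equation}\label{eq:ev}
H^0(C_0,\eta_0(H))\cong H^0(E_i,\eta_0(H))\cong\C^5.
\end{equation}
Choose a section $s$ whose divisor $D=D_1+D_2$, with $D_i\subset E_i$, is reduced and avoids the nodes. Lift $s^2$ to $\sigma\in H^0(S,2H)$ and consider the pencil
\begin{equation}\label{eq:pencil}
C_t=\{h_1h_2=t\sigma\}.
\end{equation}

\begin{lem}\label{lem:pencil}
The general $C_t$ is smooth, and $\theta_i=\cO_{C_t}(D_i)$, $i=1,2$, are distinct odd theta characteristics on it. A general point of $\cS$ arises in this way, and it determines the pencil and its member $C_0$ up to $Aut(S)$.
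\end{lem}

\pf The curve $C_0$ is smooth at the base points, so Bertini's theorem applies. The divisor of $h_i$ on $C_t$ is $2D_i$. The linear forms vanishing on $D_i$ form a space of dimension $1+h^0(E_i,\eta_0)=1$. Hence $h^0(\theta_i)=1$, and $\theta_1\neq\theta_2$ because $D_1\neq D_2$.

Conversely, let $C=\{\sigma=0\}$ carry two theta characteristics with $h^0=1$ and effective divisors $D_1,D_2$. There are unique $E_i\in|H|$ cutting $2D_i$ on $C$. Consider the conditions that the $E_i$ be smooth and transverse, and that the $D_i$ be reduced and disjoint. They are open, and we have just seen that they can be satisfied. As $\cS$ is irreducible, they hold in general. We then recover the construction with $\eta_0=\cO_{C_0}(D-H)$.\fin

A general $\xi\in\cS$ thus defines a rational curve $R_\xi\subset\A_5^-$ through $P(\xi)$, namely the image of its pencil. It is not a point, because $P$ is generically finite.

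\begin{prop}\label{pr:same}
The curve $R_\xi$ depends only on $P(\xi)$.
\end{prop}

\pf Apply Lemma \ref{lem:prim} to the map $\xi\mapsto R_\xi$, with values in a Chow variety. It suffices to find two points in a general fibre of $P$ that give the same curve.

Take $F\in V_2$ general, and an odd characteristic $\kappa$ on $A=Prym(C,\eta)=Prym(C',\eta')$. We get two distinct points $\xi,\xi'$ over $(A,\kappa)$. By Proposition \ref{pr:verra}, the tangent hyperplane to $\Theta_\kappa$ at the origin has the same equation $v\in V_1$ in both descriptions. The line $F+tv^2$ lies in $V_2$, and its first discriminants are
$$\det(M+t\,bb^t)=\det M+t\,b^t\,adj(M)\,b.$$
They form the pencil through $C$ that cuts the divisor of $v^2$ on $C$. By (P3) this divisor is $2D_1+2D_2$, so we have found the pencil of $\xi$. In the same way the second discriminants form the pencil of $\xi'$. For small $t$ the two Prym varieties of $F+tv^2$ are isomorphic, compatibly with the characteristic obtained by continuation of $\kappa$. Hence $R_\xi=R_{\xi'}$.\fin

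\subsection{The reducible member}

Put $\eta_t=\cO_{C_t}(D-H)$. On a smooth member this is $\theta_1\otimes\theta_2^{-1}$, and it specializes to $\eta_0$.

\begin{lem}\label{lem:quad}
For the pencil of a general point of $\cS$, the multiplication map
$$Sym^2H^0(C_0,\omega_{C_0}\otimes\eta_0)\to H^0(C_0,\omega_{C_0}^2)$$
is bijective.
\end{lem}

\pf Both spaces have dimension 15. Let $J=H^0(S,\mathcal{I}_D(2H))$. For $t=0$ and for general $t$ we have $\omega_{C_t}\otimes\eta_t=\cO_{C_t}(2H-D)$, so that
$$H^0(\omega_{C_t}\otimes\eta_t)=J/\langle h_1h_2-t\sigma\rangle.$$
Suppose that $q\in Sym^2J$ represents a nonzero element of the kernel. Its image in $H^0(S,4H)$ has the form $f\,h_1h_2$. This image vanishes doubly along $D$, where $C_0$ is smooth, so $f\in J$. Then $q-f\cdot(h_1h_2)$ is a nonzero element of $Sym^2J$ whose image in $H^0(S,4H)$ is zero. It remains nonzero modulo $h_1h_2-t\sigma$ for general $t$, which contradicts (P2).\fin

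Until the end of Section 3, $\Lambda$ is the root lattice $\mathsf{D}_5$ and $X$ is its standard form:
$$\Lambda=\{x\in\Z^5:\ \textstyle\sum x_j\text{ is even}\},\qquad X(x,x)=\sum x_j^2.$$
Forms on $\Lambda$ are written as matrices in the basis $e_1,\dots,e_5$ of $\Z^5$.

\begin{prop}\label{pr:period}
For a suitable symplectic splitting $\Lambda\oplus\Lambda^*$ of its homology, $Prym(C_t,\eta_t)$ has period
\begin{equation}\label{eq:arc}
\tau(t)=\frac{\log t}{2\pi i}\,X+\tau_*+O(t).
\end{equation}
As the pencil varies, $\tau_*$ fills a nonempty open set of symmetric matrices.
\end{prop}

\pf We have $H^0(T_S)=0$ and $H^1(T_S(-C_0))=H^1(\Omega^1_S(K_S))=H^1(T_S)^*=0$. Hence $H^0(T_S|_{C_0})=0$, and a neighbourhood $B$ of $C_0$ in $|2H|=\pr^{15}$ is the universal deformation of the stable curve $C_0$. Choose coordinates $(q_1,\dots,q_5,w)$ on $B$, where $w\in\C^{10}$ and $q_j$ smooths the node $p_j$.

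The \'etale cover given by $\eta_0$ extends over $B$. Its central fibre consists of two smooth curves meeting at ten points; let $\delta_j,\iota\delta_j$ be the vanishing cycles. The homology of the Prym variety is $(1-\iota)H_1(\widetilde C_t,\Z)$, with half the intersection form. For $\gamma$ in this lattice put $x_j(\gamma)=\langle\gamma,\delta_j\rangle$. The ten intersection numbers of a class in $H_1(\widetilde C_t,\Z)$ with the vanishing cycles are arbitrary integers of sum zero. So $x=(x_1,\dots,x_5)$ maps the Prym lattice onto $\Lambda$. Its kernel is Lagrangian, being spanned over $\mathbb{Q}$ by the classes $\delta_j-\iota\delta_j$. The monodromy around $q_j=0$ is $\gamma\mapsto\gamma\pm x_j(\gamma)(\delta_j-\iota\delta_j)$, that is, translation by the form $x_j^2$. By the nilpotent orbit theorem,
$$\tau=\frac1{2\pi i}\,diag(\log q_1,\dots,\log q_5)+\tau_0(q,w)$$
with $\tau_0$ holomorphic.

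By continuity, the codifferential in (P2) is still the multiplication map at $C_0$, where $H^0(\omega_{C_0}^2)$ is the fibre of the logarithmic cotangent bundle of $B$. By Lemma \ref{lem:quad} the $d\tau_{jk}$ form a basis of this fibre. Thus the ten off-diagonal entries of $\tau_0(0,w)$ are local coordinates on $\{q=0\}$, which is the locus of the curves $E_1+E_2$.

Along the pencil (\ref{eq:pencil}) we have $q_j=c_j\,s(p_j)^2\,t+O(t^2)$, with $c_j\neq0$ independent of $s$. This gives (\ref{eq:arc}). The off-diagonal entries of $\tau_*$ vary freely with $w$. By (\ref{eq:ev}), the diagonal entries vary freely with $s$.\fin

\section{The moduli space $\A_5^-$}

\subsection{A boundary divisor}

The odd characteristic $(a,b)$ carried by the arc (\ref{eq:arc}) is fixed by the translation $X$. By (\ref{eq:fix}) this means that $X(a,\Lambda)\subset\Z$. The discriminant group of $\mathsf{D}_5$ is cyclic of order four, and $a\neq0$ because the characteristic is odd. Hence $\Lambda+a$ is the coset $\Lambda'=\Z^5\setminus\Lambda$.

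The odd characteristics with this $a$ are given by $b=(\frac14,\dots,\frac14)+\frac12d$, with $d\in\Z^5$. Translation by $diag(d)$ takes them to the one with $d=0$, which we call $\kappa_0$. So we may suppose that our arcs carry $\kappa_0$.

Let $U_0$ be the group of integral symmetric bilinear forms on $\Lambda$, and $U$ the subgroup fixing $\kappa_0$. What we have just said shows that
\begin{equation}\label{eq:U}
U_0=U+Diag(\Z).
\end{equation}
Let $T=Sym_5(\C)/U$. By (\ref{eq:fix}), a point of $T$ is the same as the collection of coefficients
$$c_\tau:\Lambda'\to\C^*,\qquad c_\tau(x)=i^{\,x_1+\dots+x_5}\,e^{\pi i\tau(x,x)}$$
of the series (\ref{eq:theta}), taken up to a common factor. These functions are odd.

The centralizer of the translation $X$ in the integral symplectic group is $U_0\rtimes O(\Lambda)$. Here $O(\Lambda)=W\times\{\pm1\}$, where $W$ is the Weyl group of $\mathsf{D}_5$. The stabilizer of $\kappa_0$ in this centralizer acts on $T$ through $W$, by $c\mapsto c\circ w^{-1}$.

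Let $Y$ be a normal projective toroidal compactification of $\A_5^-$ whose fan contains the ray spanned by $X$ \cite{AMRT}. Let $\Delta\subset Y$ be the divisor of this ray. Since $X$ is positive definite, $\Delta$ lies over the zero-dimensional cusp of $\A_5$. It is birational to $(T/\C^*)/W$, where $\C^*$ is the image of the line $\C X$. The arc (\ref{eq:arc}) converges to the class of $\tau_*$ in $\Delta$.

\begin{prop}\label{pr:ruled}
The space $\A_5^-$ is birational to $\Delta\times\pr^1$.
\end{prop}

\pf The pencil of a general $\xi\in\cS$ gives a morphism $\pr^1\to Y$. Let $\lambda(\xi)\in\Delta$ be the image of $t=0$. By Proposition \ref{pr:period} the rational map $\lambda:\cS\dashrightarrow\Delta$ is dominant.

We claim that $\lambda$ factors through $P$. Otherwise, by Lemma \ref{lem:prim} and Proposition \ref{pr:same}, the closure of $R_\xi$ would contain 27 distinct points of $\Delta$. The Prym variety would then degenerate to a torus of rank five at 27 members of the pencil. Such a member is singular. It cannot have a node as its only singularity, because a degeneration of that kind has torus rank at most one. By biduality, it is therefore a singular point of the discriminant hypersurface in $|2H|$. This hypersurface has degree
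$$c_2(S)+2K_S\cdot 2H+3(2H)^2=7-20+60=47<2\cdot27,$$
and it does not contain the pencil. This proves the claim.

Write $\lambda=\rho\circ P$. The map $\rho:Y\dashrightarrow\Delta$ is constant along $R_\xi$, with value $\lambda(\xi)$. Since $Y$ is normal, $\rho$ is defined at the general point $\lambda(\xi)$ of $\Delta$, and it must fix that point. So $\Delta$ is a rational section of $\rho$. The generic fibre is an irreducible curve with a smooth rational point, hence it is geometrically irreducible. The general fibres are therefore the curves $R_\xi$, and the generic fibre is birational to $\pr^1$ over $\C(\Delta)$.\fin

\subsection{The half-spin representation}

Let $\h=\C^5$ be the reflection representation of $W$, and let
$$T_0=Sym_5(\C)/(U_0+Diag(\C)).$$
By (\ref{eq:U}) this torus is a quotient of $T$, and $W$ acts on it through its natural action on bilinear forms. The values $(c(e_1):\dots:c(e_5))$ determine the diagonal of $\tau$ modulo $\C X+Diag(2\Z)$, and $Diag(2\Z)\subset U$. So we have a $W$-equivariant open immersion $T/\C^*\to T_0\times\pr(\h)$. As $W$ acts faithfully on $\pr(\h)$, Proposition \ref{pr:ruled} gives a birational equivalence
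\begin{equation}\label{eq:T0}
\A_5^-\sim(T_0\times\h)/W.
\end{equation}

Let $\Omega$ be the set of the sixteen vectors $\frac12(\pm1,\dots,\pm1)$ with an even number of minus signs. These are the weights of the half-spin representation $\Sigma$ of $G=Spin_{10}$. Let $\mathbb{T}\subset(\C^*)^\Omega$ be the group of exponentials of affine functions. It is generated by the scalars and the image of the maximal torus of $G$.

\begin{lem}\label{lem:lattice}
The map $\tau\mapsto(e^{\pi i\tau(\omega,\omega)})_{\omega\in\Omega}$ induces a $W$-equivariant isomorphism $T_0\cong(\C^*)^\Omega/\mathbb{T}$.
\end{lem}

\pf The map is surjective, because $1$, the $x_j$ and the $x_jx_k$ with $j<k$ form a basis of the functions on $\Omega$. Diagonal forms are constant on $\Omega$. If $\beta\in U_0$, then $x\mapsto e^{\pi i\beta(\omega+x,\omega+x)}$ is a constant times a character of $\Lambda$. So the kernel contains $U_0+Diag(\C)$.

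Conversely let $\tau$ be in the kernel. Two roots $\alpha,\alpha'$ with disjoint supports are the sides of a parallelogram in $\Omega$, so $\tau(\alpha,\alpha')\in\Z$. Changing one argument at a time, we see that for distinct $j,k,l$ the class of $\tau(e_j\pm e_k,e_j\pm e_l)$ modulo $\Z$ depends only on $j$. After adding a diagonal form we may assume that these classes vanish. Then $\tau(\alpha,\alpha')\in\Z$ whenever the supports are different. If the supports are equal, write $\alpha'$ as a sum of two roots involving a third index. Thus $\tau$ is integral on all pairs of roots, and $\tau\in U_0$.\fin

We can now prove the main result.

\medskip
\noindent\textit{Proof of Theorem \ref{thm:A}:} Let $\g=\mathfrak{so}_{10}$, with Cartan subalgebra $\h$. Let $T_1$ be the quotient by $\mathbb{T}$ of the set of spinors all of whose weight components are nonzero. By Lemma \ref{lem:lattice} it is a torsor under $T_0$, with a compatible action of $W$. Conjugating a general element of $\g$ into $\h$ gives
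$$(\pr(\Sigma)\times\g)/G\sim(T_1\times\h)/W.$$
Over the field $K=\C(\h)^W=\C(\g)^G$, the generic fibre of $(T_1\times\h)/W$ is a torsor under the generic fibre of $(T_0\times\h)/W$. The adjoint quotient $\g\to\h/W$ has a section \cite{Ko}. Together with a general constant spinor, this section gives a $K$-point of the torsor. The torsor is therefore trivial, and (\ref{eq:T0}) yields $\A_5^-\sim(\pr(\Sigma)\times\g)/G$.

It remains to show that this quotient is rational. Consider the grading
$$\g=\g_{-1}\oplus\g_0\oplus\g_1,\qquad\g_{\pm1}=\C^8,\quad\g_0=\mathfrak{so}_8\oplus\C.$$
By Igusa \cite{I}, $G$ has an open orbit on $\pr(\Sigma)$. The image of the stabilizer in $SO_{10}$ is $(Spin_7\times\C^*)\ltimes\exp\g_1$, where $\C^*$ defines the grading and $Spin_7$ acts on $\C^8$ by the spin representation. We must compute the invariants of this group in $\C(\g)$.

It has an open orbit on $\g/(\g_0\oplus\g_1)$. The stabilizer of a point $y_0\in\g_{-1}$ of that orbit is $G_2\ltimes\exp\g_1$, up to the centre of $SO_{10}$. On $y_0+\g_0+\g_1$, the element $\exp u$ translates the $\g_0$-component by $[u,y_0]$. The map $u\mapsto[u,y_0]$ is injective, and $\g_0=[\g_1,y_0]\oplus\mathfrak{so}_7$. So every orbit of $\exp\g_1$ meets $y_0+\mathfrak{so}_7+\g_1$ exactly once, and our field is
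$$\C(\mathfrak{so}_7\oplus\g_1)^{G_2}=\C(Lie(G_2)\oplus\C^7\oplus\C^7\oplus\C)^{G_2}=\C(\mathfrak{t}\oplus\C^7\oplus\C^7\oplus\C)^N.$$
Here $\mathfrak{t}$ is a Cartan subalgebra of $G_2$ and $N$ is its normalizer.

Let $\C^6\subset\C^7$ be the sum of the nonzero weight spaces. Choose weight coordinates $a_j,b_j$ in which the invariant quadratic form is $\sum_{j=1}^3a_jb_j$. The invariants of the maximal torus in $\C(\C^6)$ are generated by $r_j=a_jb_j$ and $m=a_1a_2a_3$. The central involution of the Weyl group $\mathfrak{S}_3\times\{\pm1\}$ fixes the $r_j$ and sends $m$ to $c\,r_1r_2r_3/m$, for some constant $c$. Its fixed field is $\C(r_1,r_2,r_3,\zeta)$, where $\zeta=m+c\,r_1r_2r_3/m$. The group $\mathfrak{S}_3$ permutes the $r_j$ and acts on $\zeta$ by a character. Hence $N$ acts generically freely on $\C^6$, and $\C(\C^6)^N$ is rational. By descent of vector bundles (the no-name lemma), our field is purely transcendental over $\C(\C^6)^N$.\fin

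\section{The moduli spaces $\A_4^{\pm}$}

\subsection{Plane quartics with two tritangent conics}

\begin{prop}\label{pr:four}
The spaces $\A_4^+$ and $\A_4^-$ are unirational.
\end{prop}

\pf Take general conics $Q_1,Q_2$ and a general divisor $D_i$ of degree three on each. On the genus 3 curve $Q=Q_1+Q_2$, the bundle $\cO_Q(4)(-2D_1-2D_2)$ is general of bidegree $(2,2)$, so it has $h^0=2$. Thus the quartics $B$ with $B\cdot Q_i\geq2D_i$ form a net. The data $(Q_i,D_i,B)$ are parametrized by a rational variety $Z$ of dimension $10+6+2=18$.

At a general point of $Z$ we have $B\cdot Q_i=2D_i+r_i+r_i'$, with $r_i,r_i'$ general points of $Q_i$. The curve $B$ is smooth, by Bertini's theorem for the pencil spanned by $B$ and $Q$. Let $p_1+p_2$ and $p_3+p_4$ be the residual intersections of $B$ with the lines $\overline{r_1r_1'}$ and $\overline{r_2r_2'}$. Letting $B$ tend to $Q$ in the pencil shows that these four points are distinct. The bundles $\theta_i=\cO_B(D_i)$ satisfy
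$$h^0(\theta_i)=1,\qquad\theta_1^2=\omega_B(p_1+p_2),\qquad\theta_2^2=\omega_B(p_3+p_4).$$
The square of the section of $\theta_1$ is a differential with poles at $p_1$ and $p_2$. Indeed it would otherwise be regular, and $D_1$ would be collinear. The same holds for $\theta_2$.

The bundle $\eta=\theta_1\otimes\theta_2\otimes\omega_B^{-1}$ defines a double cover $\pi:\widetilde B\to B$, branched at the $p_j$, with ramification points $\tilde p_j$. The cover determines our data up to projectivities and finitely many choices. Hence $Z$ dominates the ten-dimensional moduli space of such covers, on which the Prym map is generically finite \cite{BCV,NR}.

Identify $p_1$ with $p_2$ and $p_3$ with $p_4$, and do the same on $\widetilde B$. We get a cover $\widetilde C\to C$ of nodal curves. By Beauville (\cite{B1}, Section 3), its Prym variety $A$ is a ppav of dimension four, isogenous to that of $\pi$, and its theta divisor $\Xi$ is described as in the first sentence of (P3). So $Z$ dominates $\A_4$. It remains to choose two characteristics on $A$, of opposite parity, in a canonical way.

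Let $L=\pi^*\theta_1(\tilde p_3+\tilde p_4)$. Then $\pi_*L=\theta_1\oplus\theta_2$. So $H^0(L)$ has a basis $s_1,s_2$, with divisors $\pi^*D_1+\tilde p_3+\tilde p_4$ and $\pi^*D_2+\tilde p_1+\tilde p_2$. Glue $L$ to a bundle $L_-$ on $\widetilde C$ in such a way that both sections descend. The norms of $s_1$ and $s_2$ are the two differentials above, so the residue theorem shows that $L_-$ has norm $\omega_C$. Changing the sign of both gluings gives a bundle $L_+$ with the same norm. We have $h^0(L_-)=2$ and $h^0(L_+)=0$.

The involution $\iota$ of $\widetilde B$ lifts to $L$, and acts with equal signs on fibres that are glued together. Hence $\iota^*L_\pm\cong L_\pm$, and the two divisors $\Xi-L_\pm$ are symmetric. The divisor $\Xi-L_+$ misses the origin, so it is even. The divisor $\Xi-L_-$ contains the origin, so it is odd, since a general ppav has no vanishing theta-null. Therefore $Z$ dominates both $\A_4^+$ and $\A_4^-$.\fin

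\section{Pluricanonical forms}

\subsection{An extension criterion}

In this section we assume that $n\geq3$ or $g\geq5$. By a \textit{degeneration} in $\A_g(n)^\pm$ we mean an arc whose period, in some symplectic basis, is
$$\tau(t)=\frac{\log t}{2\pi i}\,\beta+\tau_0(t).$$
Here $\tau_0$ is holomorphic at $t=0$, and $\beta\neq0$ is a positive semidefinite integral form which is divisible by $n$ and fixes the characteristic. Modular forms are evaluated in that basis. We write $d\tau=\bigwedge_{j\leq k}d\tau_{jk}$. The following is a version of Tai's criterion.

\begin{lem}\label{lem:tai}
Let $f$ be a modular form of weight $k(g+1)$ on $\A_g(n)^\pm$. If $f=O(t^k)$ along every degeneration, then $f\,d\tau^{k}$ is regular on every smooth projective model.
\end{lem}

\pf Choose coordinates $(t,w)$ at a general point of a prime divisor $\{t=0\}$ of the model. The local monodromy $\gamma$ is quasi-unipotent, and it is defined up to sign if $n=1$.

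Suppose first that $\pm\gamma$ is unipotent, which is always the case for $n\geq3$. Then $\tau=\frac{\log t}{2\pi i}\beta+\tau_0(t,w)$. The form $d\tau$ is regular if $\beta=0$, and has at most a simple pole otherwise. So the hypothesis gives the result.

In the remaining case $g\geq5$. Let $m$ be the order of the semisimple part of $\gamma$ and put $t=u^m$. After this base change we get a semi-abelian family, with an action of $\mu_m$ and Hodge bundle $\mathbb{E}$. The form $f$ is a regular section of a power of $\det\mathbb{E}$, and $d\tau$ is the determinant of the equivariant Kodaira--Spencer map $Sym^2\mathbb{E}\to\Omega^1(\log u)$. The target has the invariant frame $du/u,\,dw$. Choose a frame of the source consisting of eigenvectors that transform like $u^{a_j}$, with $0\leq a_j<m$. The determinant is then divisible by $u^{\sum a_j}$.

A generator of $\mu_m$ acts on the abelian part of the central fibre and on the character lattice of its toric part. An element of finite order in $GL(r,\Z)$ fixes a point of the Siegel space of genus $r$. So the eigenvalues on $\mathbb{E}$ are those of an automorphism, different from $\pm1$, of a ppav of dimension $g$. For such automorphisms Tai \cite{T} proved that $\sum a_j/m\geq1$ when $g\geq5$. Hence $f\,d\tau^k$ is a holomorphic multiple of $t^k(dt/t\wedge dw)^k$.\fin

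By (\ref{eq:fix}), a degeneration with characteristic $(a,b)$ satisfies one of the following.
\begin{enumerate}
\item[(I)] The radical of $\beta$ does not meet $\Z^g+a$. Then $\beta(x,x)\geq n/4$ on this coset. All Taylor coefficients of $\vartheta_{a,b}$ at $z=0$ are $O(t^{n/8})$.
\item[(II)] The radical of $\beta$ meets $\Z^g+a$. Then $\beta(x,x)\in2n\Z$ for all $x$ in $\Z^g$ or in $\Z^g+a$.
\end{enumerate}

\subsection{The theta-null divisor}

Let $\Phi=\sum c(Q)e^{2\pi i\,tr(Q\tau)}$ be a nonzero cusp form of weight $w$ for $Sp(2g,\Z)$. Its \textit{order} $\nu$ is the least value of $x^tQx$ with $c(Q)\neq0$ and $0\neq x\in\Z^g$. Its \textit{slope} is $w/\nu$.

\begin{prop}\label{pr:slope}
Suppose that there is a cusp form of slope $s$. If $s<n(g+1)$, both spaces $\A_g(n)^\pm$ are of general type. If $\frac s2+2<n(g+1)$, then $\A_g(n)^+$ is of general type.
\end{prop}

\pf For two positive definite forms, the trace of the product is at least the product of the minima \cite{BC}. Apply this to the nondegenerate part of $\beta$ and the corresponding block of $Q$. It gives $\Phi=O(t^{n\nu})$ in case (I) and $\Phi=O(t^{2n\nu})$ in case (II).

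On $\A_g(n)^+$ we also have the nonzero form $\vartheta_{a,b}(0,\tau)^8$, of weight four. The product $\Phi\,\vartheta_{a,b}(0,\tau)^{8\nu}$ has weight $w+4\nu$, and it is $O(t^{2n\nu})$ in both cases.

Under either hypothesis we thus have a nonzero form $f$ which is $O(t^k)$ along all degenerations, and whose weight is $k(g+1)-\varepsilon$ with $\varepsilon>0$. By Lemma \ref{lem:tai}, $f^jh\,d\tau^{jk}$ is regular for every modular form $h$ of weight $j\varepsilon$. So the plurigenera have maximal growth.\fin

\subsection{Cubic threefolds and the moduli space $\A_6^-$}

\begin{prop}\label{pr:six}
The Kodaira dimension of $\A_6^-$ is at least $10$.
\end{prop}

\pf Expand the odd theta function as $\vartheta=\ell+c+\cdots$, with $\ell$ linear and $c$ cubic in $z\in\C^6$. The restriction of $c$ to $\{\ell=0\}$ is a cubic form in five variables. We show that its invariants are pluricanonical forms, and then that it is a general cubic.

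Let $I$ be an $SL_5$-invariant of cubics, of degree $5e$. By Clebsch's transfer principle there is a joint $SL_6$-invariant $\tilde I(\ell,c)$, of bidegree $(3e,5e)$, with $\tilde I(z_6,c)=I(c|_{z_6=0})$. It is unchanged if a multiple of $\ell$ is added to $c$, and $GL_6$ acts on it by $\det^{3e}$. By the theta transformation formula it is a modular form on $\A_6^-$, of weight $8e/2+3e=7e$.

In case (I) it is $O(t^e)$, because it has total degree $8e$. In case (II), choose the basis so that $x_6=0$ on the radical of $\beta$. Every Taylor coefficient of a monomial involving $z_6$ is then $O(t)$. Each term of $\tilde I$ has weight $3e$ with respect to $z_6$, so it contains at least $e$ such coefficients. By Lemma \ref{lem:tai}, $\tilde I\,d\tau^e$ is a regular pluricanonical form.

Now take a smooth cubic $f=y_0^3+y_0f_2+f_3$, where $f_2,f_3$ are forms in $y_1,\dots,y_4$. The theta divisor of its intermediate Jacobian has a unique singular point, with tangent cone $\{f=0\}$ \cite{B3}. So there is an odd theta function $\vartheta'$ of genus five whose expansion begins with $f$. Letting $\tau_{66}\to i\infty$ in (\ref{eq:theta}), with $a_6=\frac12$ and $b_6=0$, we see that for any $p\in\C^5$ the function
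$$e^{z_6}\vartheta'(y+p)+e^{-z_6}\vartheta'(y-p)$$
is a limit of odd theta functions of genus six, up to constant factors and linear changes of variables. Take $p=\epsilon p_0$ with $p_0=(1,0,0,0,0)$, replace $y$ by $\epsilon y$, divide by $\epsilon^3$, and let $\epsilon\to0$. The same then holds for
$$e^{z_6}f(y+p_0)+e^{-z_6}f(y-p_0).$$
The linear term of this function is $2(z_6+3y_0)$. On the hyperplane $z_6=-3y_0$ its cubic term is $2(y_0^3-2y_0f_2+f_3)$, which is a general cubic. Hence the map from $\A_6^-$ to the ten-dimensional moduli space of cubic threefolds is dominant. As this map is given by pluricanonical forms, the proposition follows.\fin

\noindent\textit{Proof of Theorem \ref{thm:B}:} For $g=2,3$ the spaces $\A_g^\pm$ are dominated by $\A_g(2)$, which is rational \cite{DO}. The other spaces in the list are unirational by Proposition \ref{pr:four}, Theorem \ref{thm:A} and \cite{Bo}. The space $\A_6^-$ is treated in Proposition \ref{pr:six}. For $g\geq7$ all our spaces are finite covers of $\A_g$, which is of general type \cite{M2}.

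For $g=2,3,4,5,6$ there are cusp forms of slope
$$s=10,\quad9,\quad8,\quad\frac{108}{14},\quad\frac{1100}{146}$$
respectively. The first two come from the product of the even theta constants. The others come from Mumford's computation of the class of the Andreotti--Mayer divisor \cite{M2}. If $n\geq3$ and $(g,n)\neq(2,3)$, then $s<n(g+1)$. The spaces still to be considered are $\A_2(3)^+$, $\A_5^+$ and $\A_6^+$. For these the inequality $\frac s2+2<n(g+1)$ reads
$$7<9,\qquad\frac{41}{7}<6,\qquad\frac{421}{73}<7.$$
Proposition \ref{pr:slope} completes the proof.\fin

\end{document}
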